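\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\Tt}{\mathbb T}
\newcommand{\NN}{\mathcal N}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Global linearization of commuting diffeomorphisms]{Global linearization of commuting Gevrey and analytic circle diffeomorphisms with a subexponential arithmetical condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that commuting $s$-Gevrey circle diffeomorphisms (real-analytic if $s=1$) are simultaneously $s$-Gevrey conjugate to rotations if their rotation numbers $\alpha_i$ generate with $1$ a group of rank at least three and $\max_i\operatorname{dist}(q\alpha_i,\Zz)\geq\exp(-Cq^\theta)$ for some $\theta<1/s$. No closeness to rotations is assumed. For $s>1$ the exponent $1/s$ is optimal, even for the local problem. For a single diffeomorphism the statement is false however small $\theta>0$ is. The proof renormalizes the action three times, at places chosen by averaging, and ends with a Newton scheme.
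\end{abstract}

\maketitle

\section{Introduction}

A system that is topologically conjugate to a minimal translation need not be conjugate to it within its own regularity class. The answer depends on the arithmetic of the frequencies, and also on the distance to the translation. Close to the translation, small divisors can be handled in any dimension. Far from it the theory is essentially confined to the circle, where Yoccoz~\cite{Y02} discovered that the distance matters. The Brjuno condition linearizes analytic diffeomorphisms near a rotation, but the global statement requires the stronger condition $\mathcal H$. For every $\theta>0$, this condition fails for some numbers whose denominators satisfy $\log q_{n+1}=O(q_n^\theta)$.

We prove that such examples cannot exist when there are several frequencies. Consider commuting orientation preserving circle diffeomorphisms $f_1,\dots,f_d$, with rotation vector $\alpha=(\alpha_1,\dots,\alpha_d)\notin\Qq^d$. They are the holonomy maps of a codimension one foliation of $\Tt^{d+1}$, which for $d=1$ is given by a flow on the two-torus. By Denjoy's theorem a homeomorphism $h$ conjugates all of them to rotations, and the problem is to find the regularity of $h$. Put
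$$
\Gamma=\Zz+\alpha_1\Zz+\dots+\alpha_d\Zz,
\qquad
\eps_\alpha(q)=\max_i\operatorname{dist}(q\alpha_i,\Zz).
$$
Let $\vartheta(\alpha)\in[0,\infty]$ be the infimum of the $\theta>0$ for which there is $C$ with
\begin{equation}\label{arith}
\eps_\alpha(q)\geq\exp(-Cq^\theta),\qquad q\geq1.
\end{equation}

\begin{theorem}\label{main}
Let $s\geq1$. Suppose that $\Gamma$ has rank at least three and that $\vartheta(\alpha)<1/s$. Then any commuting $s$-Gevrey circle diffeomorphisms with rotation vector $\alpha$ are simultaneously conjugate to rotations by an $s$-Gevrey diffeomorphism. In particular, if $\vartheta(\alpha)<1$, analytic diffeomorphisms are analytically linearizable.
\end{theorem}

The hypothesis on the rank holds, for instance, if $1,\alpha_1,\alpha_2$ are rationally independent. It cannot be removed (Remark~\ref{rank two}). The exponent cannot be improved for $s>1$.

\begin{theorem}\label{sharp}
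Let $\alpha\notin\Qq^d$ and $\vartheta(\alpha)>0$. There are commuting circle diffeomorphisms with rotation vector $\alpha$, which are $s$-Gevrey for every $s>\max\{1,1/\vartheta(\alpha)\}$, and whose conjugacy $h$ is not Lipschitz. They can be taken arbitrarily close to the rotations in any given Gevrey norm with such an index.
\end{theorem}

Thus, for each $\alpha$ with $\Gamma$ of rank at least three, the global problem is settled for every $s>1$ other than $s=1/\vartheta(\alpha)$, and its answer is that of the local problem. In the class of maps that are $s'$-Gevrey for all $s'>s$, where $s\geq1$, the condition $\vartheta(\alpha)<1/s$ is necessary and sufficient. We do not decide the case $s=1/\vartheta(\alpha)$, and we do not claim that $\vartheta(\alpha)<1$ is necessary in the analytic class.

Adding a component to $\alpha$ does not increase $\vartheta(\alpha)$. So Theorem~\ref{main} has the following consequence for a single map.

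\begin{corollary}
Let $s\geq1$ and let $f$ be an $s$-Gevrey circle diffeomorphism whose irrational rotation number $\alpha$ satisfies $\log q_{n+1}=O(q_n^\theta)$ for some $\theta<1/s$. Either $f$ is $s$-Gevrey linearizable, or every orientation preserving $s$-Gevrey diffeomorphism commuting with $f$ has its rotation number in $\Qq+\Qq\alpha$. In the second case these diffeomorphisms form a countable group.
\end{corollary}

By contrast, uncountable centralizers are generic among smooth diffeomorphisms with a given Liouville rotation number~\cite{Y95}, and they occur for some non-linearizable analytic dynamics~\cite{PM}.

The proof starts from an element of the action with a tiny rotation number $\eta$. Because of its Gevrey regularity, its displacement has only about $(\log1/\eta)^s$ large oscillations. Between two of them the map can be straightened to a translation. In this coordinate, the short words of the group that do not jump over an oscillation are exponentially close to translations. Rank three supplies such a word independent of the first element, hence a new element with a far smaller rotation number and controlled derivatives. After two such steps, the inequality $\vartheta(\alpha)<1/s$ provides a whole generating set of short words between two oscillations. The problem has then become local.

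The global theory of one smooth diffeomorphism is due to Herman~\cite{H} and Yoccoz~\cite{Y84}; see~\cite{EFK} for a survey. Moser~\cite{M} proved the local theorem for commuting diffeomorphisms under the simultaneous diophantine condition $\eps_\alpha(q)\geq cq^{-\tau}$, and asked for its global version. This was obtained by Fayad and Khanin~\cite{FK} in the smooth and analytic classes, and it is the result closest to ours. Their condition implies $\vartheta(\alpha)=0$. We know of no earlier global result beyond it, apart from applying Yoccoz's theorem to one element of the group. In the Gevrey class, Lopes Dias and Gaiv\~ao~\cite{LDG} and Bounemoura and F\'ejoz~\cite{BF} proved local linearization of torus flows under a Brjuno type condition, and Bounemoura~\cite{B} found the optimal local condition. The first of these papers points to the lack of non-perturbative results in higher dimensions.

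Several tools are borrowed. Passing to the quotient by one element, and gaining exponential smallness from periodicity, is Yoccoz's renormalization~\cite{Y02}. Petkovi\'c~\cite{P} has recently used the quotient circle to renormalize smooth commuting pairs. Lemma~\ref{words} combines the distortion argument of Denjoy and Schwartz~\cite{S} with an average over positions; averages over words were used for commuting maps in~\cite{DKN}. The Newton scheme exploits commutation as in~\cite{M}, and Theorem~\ref{sharp} uses successive conjugations~\cite{AK,H}. Theorem~\ref{main} does not rely on the theorems of Herman, Yoccoz, or Fayad and Khanin.

Section~\ref{s:prel} fixes the notation. Sections~\ref{s:arith} and~\ref{s:spaces} contain the arithmetical and functional estimates. The straightening coordinate is built in section~\ref{s:coord} and used for renormalization in section~\ref{s:renorm}. Section~\ref{s:conj} proves the two theorems, and the appendix contains the local result.

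\section{Preliminaries}\label{s:prel}

Write $T_\beta(x)=x+\beta$. A circle diffeomorphism is an increasing diffeomorphism $f$ of $\Rr$ that commutes with $T_1$. If its rotation number is $\beta$, then $f-T_\beta$ vanishes somewhere. A function $u$ is $s$-Gevrey if on each compact interval $|D^ku|\leq CB^kk!^s$ for some $B,C$ and all $k$. This class is stable under products, composition and inversion of diffeomorphisms. For $s>1$ it contains bump functions. The length of an interval $J$ is $|J|$, and $3J$ is the concentric interval of length $3|J|$.

Let $f_1,\dots,f_d$ be commuting $s$-Gevrey circle diffeomorphisms with $\alpha\notin\Qq^d$. A homeomorphism of $\Rr$ commuting with a dense group of translations is a translation. Hence Denjoy's theorem gives an increasing homeomorphism $h$, commuting with $T_1$ and unique up to a translation of its argument, such that $f_i\circ h=h\circ T_{\alpha_i}$ for all $i$. The maps
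$$
f_\gamma=h\circ T_\gamma\circ h^{-1},\qquad\gamma\in\Gamma,
$$
are $s$-Gevrey. We denote by $w(\gamma)$ the word length of $\gamma$ in the generators $\pm1,\pm\alpha_1,\dots,\pm\alpha_d$, and by $|\gamma|$ its absolute value. The invariant measure $\mu$ is defined by $\mu(h(I))=|I|$.

If $\eta\in\Gamma$ is positive, each fundamental domain $[x,f_\eta(x)]$ has measure $\eta$. Counting these domains, if $0<a\leq f_\eta-\id\leq b$ on an interval $J$, then
\begin{equation}\label{count}
\frac{|J|}{b}-1\leq\frac{\mu(J)}{\eta}\leq\frac{|J|}{a}+1.
\end{equation}

The letters $c,C$ denote positive constants that may change from line to line. They depend only on the action and on fixed parameters such as $s,\theta,\delta,m$.

\section{Small elements of the rotation group}\label{s:arith}

\subsection{Independent small elements}

Suppose that $\Gamma$ has rank at least three. Choose three rationally independent numbers among $1,\alpha_1,\dots,\alpha_d$, and identify the group $\Gamma_0$ they generate with $\Zz^3$. For $\eta\in\Gamma_0\setminus\{0\}$, let $p(\eta)\geq1$ be the sup-norm of a primitive vector on the line through $\eta$. If $\eta$ is primitive, then $w(\eta)\leq3p(\eta)$.

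\begin{lemma}\label{dirichlet}
\begin{enumerate}
\item There are arbitrarily small positive primitive $\eta\in\Gamma_0$ with $p(\eta)\leq C\eta^{-1/2}$.
\item For every $\eta\in\Gamma_0\setminus\{0\}$ and $R\geq3$ there is $\gamma\in\Gamma_0\setminus\Qq\eta$ with
$$
w(\gamma)\leq R,\qquad|\gamma|\leq C\left(\frac1{R^2}+\frac1{R\,p(\eta)}\right).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N\geq1$. The $(N+1)^3$ points of $\{0,\dots,N\}^3$ correspond to real numbers in an interval of length $CN$. Two of them differ by at most $CN^{-2}$. Dividing their difference by the greatest common divisor of its coordinates, and changing its sign if necessary, gives (1).

A line parallel to $\eta$ contains at most $1+N/p(\eta)$ of these points. So we can select at least $(N+1)^3/(1+N/p(\eta))\geq4$ of them on distinct lines. Two of the selected numbers differ by at most $CN^{-2}(1+N/p(\eta))$. Take $N=\lfloor R/3\rfloor$.
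\end{proof}

\subsection{Small generators}

\begin{lemma}\label{generators}
Assume~\eqref{arith} and let $0<t<1$. There are generators $\gamma_1,\dots,\gamma_{d+2}\in[0,t]$ of $\Gamma$ with $w(\gamma_i)\leq\exp(Ct^{-\theta})$ and the following property. For $0<\eta\leq t$, the vector $\beta=(\gamma_i/\eta)_i$ satisfies
$$
\log\frac1{\eps_\beta(\nu)}\leq C\left(\frac\nu\eta\right)^\theta,\qquad\nu\geq1.
$$
\end{lemma}

\begin{proof}
Consider the points $k\cdot\alpha\bmod1$ with $k\in\{0,\dots,R-1\}^d$. Their normalized exponential sum at frequency $q$ is a product of $d$ geometric sums, and its modulus is at most $1/(2R\,\eps_\alpha(q))$. By the Erd\H os--Tur\'an inequality~\cite[Chapter 2, Theorem 2.5]{KN}, for every $N\geq1$ their discrepancy is at most
$$
\frac CN+C\sum_{q=1}^N\frac1{qR\,\eps_\alpha(q)}.
$$
This is less than $t/2$ if $N=\lceil C'/t\rceil$ and $R=\lceil\exp(C''t^{-\theta})\rceil$, with $C'$ and then $C''$ large. Hence there is $\gamma_*\in\Gamma\cap[t/2,t]$ with $w(\gamma_*)\leq\exp(Ct^{-\theta})$. The required elements are $\gamma_*$ and the remainders of $1,\alpha_1,\dots,\alpha_d$ modulo $\gamma_*$.

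Each of $1,\alpha_1,\dots,\alpha_d$ is an integer combination of these elements with coefficients bounded by $C/t$. So $\nu/\eta$ and all $\nu\alpha_i/\eta$ are within $C\eps_\beta(\nu)/t$ of integers. If $q$ is the integer nearest to $\nu/\eta$, then $1\leq q\leq2\nu/\eta$ and $\eps_\alpha(q)\leq C\eps_\beta(\nu)/t$. Now use~\eqref{arith} and $\log(C/t)\leq C\eta^{-\theta}$.
\end{proof}

\section{Functional spaces}\label{s:spaces}

\subsection{Gevrey norms}

We use a pointwise version of the norms of Marco and Sauzin~\cite{MS}. For $u$ smooth near $x$ and $r>0$, let
$$
[u]_{x,r}=\sum_{k\geq0}\frac{r^k}{k!^s}|D^ku(x)|,
\qquad
\|u\|_r=\sup_{x\in\Rr}[u]_{x,r}.
$$
A periodic function is $s$-Gevrey iff $\|u\|_r<\infty$ for some $r>0$. Note that
\begin{equation}\label{exp}
\sum_{k\geq0}\frac{z^k}{k!^s}\leq\exp(sz^{1/s}),\qquad z\geq0.
\end{equation}

\begin{lemma}\label{norms}
For $0<\sigma<1$:
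\begin{enumerate}
\item $[uv]_{x,r}\leq[u]_{x,r}[v]_{x,r}$;
\item $[u-u(x)]_{x,r}\leq r[Du]_{x,r}$ and $[u-u(x)]_{x,\sigma r}\leq\sigma[u]_{x,r}$;
\item $[u\circ v]_{x,r}\leq[u]_{v(x),r'}$ whenever $[v-v(x)]_{x,r}\leq r'$;
\item $r[Du]_{x,(1-\sigma)r}\leq C\sigma^{-s}[u]_{x,r}$.
\end{enumerate}
Statements (1)--(3) also hold for the sums truncated at order $K$. In the first inequality of (2), the right side is then needed only up to order $K-1$.
\end{lemma}

\begin{proof}
In terms of Taylor coefficients, $[u]_{x,r}=\sum|u_k|r^k/k!^{s-1}$. Then (1) follows from $j!\,(k-j)!\leq k!$, and (3) from
$$
p!\,k_1!\cdots k_p!\leq(k_1+\dots+k_p)!,\qquad k_i\geq1.
$$
Statement (2) is immediate, and (4) follows from $(k+1)^s(1-\sigma)^k\leq C\sigma^{-s}$.
\end{proof}

\subsection{Nonlinearity}

For an increasing diffeomorphism $\phi$ define
$$
\NN(\phi,x,r)=r\,[D\log D\phi]_{x,r}.
$$
This quantity is invariant under affine changes of variable, if $r$ is rescaled accordingly. For $\sigma\leq1$ we have $\NN(\phi,x,\sigma r)\leq\sigma\NN(\phi,x,r)$. By Lemma~\ref{norms}(1) and (2),
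\begin{equation}\label{derivative}
[D\phi]_{x,r}\leq D\phi(x)\,e^{\NN(\phi,x,r)}.
\end{equation}
We say that $\phi$ is \emph{$r$-regular at $x$} if $\NN(\phi,x,r)\leq1/2$.

\begin{lemma}\label{regular}
\begin{enumerate}
\item If $\phi$ is $r$-regular at $x$ and $\psi$ is $r'$-regular at $\phi(x)$, then $\psi\circ\phi$ is $\frac13\min\{r,r'/D\phi(x)\}$-regular at $x$.
\item Let $\Phi_0=\id$ and $\Phi_i=\phi_i\circ\dots\circ\phi_1$. Then $\Phi_j$ is $r$-regular at $x$ provided that
$$
\sum_{i=0}^{j-1}\NN\bigl(\phi_{i+1},\Phi_i(x),2rD\Phi_i(x)\bigr)\leq\frac12.
$$
\item If $\phi$ is $r$-regular at $x$, then $\phi^{-1}$ is $\frac12rD\phi(x)$-regular at $\phi(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The chain rule, Lemma~\ref{norms} and~\eqref{derivative} give
$$
\NN(\psi\circ\phi,x,r)\leq\NN(\phi,x,r)+\NN\bigl(\psi,\phi(x),e^{\NN(\phi,x,r)}rD\phi(x)\bigr).
$$
This implies (1). It also implies (2) by induction, since $e^{1/2}<2$.

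For (3), put $\psi=\phi^{-1}$, $y=\phi(x)$ and $\varrho=rD\phi(x)/2$. Suppose that the sum $\NN(\psi,y,\varrho)$, truncated at order $K-1$, is at most $1/2$. This is vacuous for $K=0$. Then, up to order $K$, we have $\varrho[D\psi]_{y,\varrho}\leq r$ and $[\psi-x]_{y,\varrho}\leq r$. The identity
$$
D\log D\psi=-(D\log D\phi)\circ\psi\cdot D\psi
$$
gives the bound $1/2$ at order $K$.
\end{proof}

\begin{lemma}\label{periodic}
Let $g$ be a circle diffeomorphism with rotation number $\beta$ which is $\varrho$-regular at every point, with $\varrho\geq e^s$. For $\ell\leq\varrho/e$,
$$
\|g-T_\beta\|_\ell\leq C\exp\bigl(s\ell^{1/s}-\varrho^{1/s}/e\bigr).
$$
\end{lemma}

\begin{proof}
Let $\varphi=g-T_\beta$. As $Dg=1$ somewhere, $Dg\leq C$ everywhere. By~\eqref{derivative}, $|D^{k+1}\varphi|\leq Ck!^s\varrho^{-k}$ for $k\geq1$. Each $D^j\varphi$, $j\geq0$, is $1$-periodic and has a zero, so $\|D^j\varphi\|_{C^0}$ is non-decreasing in $j$.

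Let $k=\lfloor\varrho^{1/s}/e\rfloor$. For $j\leq k$ we obtain $|D^j\varphi|\leq Ce^{-k}$. For $j>k$ we obtain $|D^j\varphi|\,\ell^j/j!^s\leq Ce^{-j}$. Sum over $j$ and use~\eqref{exp}.
\end{proof}

\section{Coordinate transformations}\label{s:coord}

\subsection{Distortion of long words}

\begin{lemma}\label{words}
Let $\gamma_1,\dots,\gamma_m\in\Gamma$ have word length at most $R\geq1$, and let $J^*$ be an interval with $0<\mu(J^*)\leq1$. There is an interval $J\subset J^*$, with $\mu(J)=c\,\mu(J^*)/R$, such that every $f_{\gamma_i}$ is $|J|$-regular at all points of $3J$.
\end{lemma}

\begin{proof}
Choose $B\geq1$ such that $\|D\log Df_e\|_{1/B}\leq B$ for $e=\pm1,\pm\alpha_i$, and put $c_0=1/(10B)$. Write an element $\gamma$ as a shortest sum of generators, with partial sums $\sigma_j$. For an interval $J$ put $J_j=f_{\sigma_j}(J)$, and suppose that
\begin{equation}\label{short}
\sum_{0\leq j<w(\gamma)}|J_j|\leq c_0.
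\end{equation}

We claim that $\log Df_{\sigma_j}$ oscillates by at most $6Bc_0<\log2$ on $3J$. If this holds at the index $j$, then
$$
Df_{\sigma_j}\leq2|J_j|/|J|\ \text{ on }3J,\qquad|f_{\sigma_j}(3J)|\leq6|J_j|,
$$
so the next letter adds at most $6B|J_j|$ to the oscillation. The claim follows by induction. For $r=|J|$, the sum in Lemma~\ref{regular}(2) is now at most $4Bc_0<1/2$. So $f_\gamma$ is $|J|$-regular on $3J$.

Now take $J=h([t,t+\tau])$. Since $h-\id$ is periodic, the mean of
$$
|J_j|=h(t+\sigma_j+\tau)-h(t+\sigma_j)
$$
over a period of $t$ is $\tau$. Within one period, the $t$ for which~\eqref{short} fails for some $\gamma_i$ therefore have measure at most $mR\tau/c_0$. For $\tau=c_0\mu(J^*)/(4mR)$ this is $\mu(J^*)/4$. The $t$ for which $J\subset J^*$ form an interval of length at least $\mu(J^*)/2$, so one of them is suitable.
\end{proof}

\begin{defn}
Let $0<\tau\leq1$. A positive $\eta\in\Gamma$ is \emph{$\tau$-tame} if there is an interval $J$ with $\mu(J)=\tau$ such that $f_\eta$ is $|J|$-regular at all points of $3J$.
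\end{defn}

Tameness persists when $\tau$ is decreased. By Lemma~\ref{words}, every positive $\eta\in\Gamma$ is $c/w(\eta)$-tame.

\subsection{An interval without large oscillations}\label{s:slow}

In the rest of this section $s>1$ and $0<\delta\leq1/100$ are fixed, and $\eta$ is $\tau$-tame. We write
\begin{equation}\label{notation}
F=f_\eta,\qquad u=F-\id>0,\qquad\Lambda=\log\frac1\eta,\qquad n=\tau\eta^{2\delta-1},
\end{equation}
and we assume that $n\geq\eta^{-\delta}$. All statements hold for $\eta$ small enough. The smallness required, and the terms $o(1)$ as $\eta\to0$, are uniform in $\tau$.

\begin{lemma}\label{slow}
There are an interval $J'$ and $b>0$ such that:
\begin{enumerate}
\item $c\tau\Lambda^{-s}\leq\mu(J')\leq1$, and $b\eta^\delta/4\leq u\leq b$ on $J'$;
\item $|Du|=o(1/n)$ on $J'$;
\item if $j\in\Zz$ and both $x$ and $F^j(x)$ lie in $J'$, then $F^j$ is $\frac13nu(x)$-regular at $x$ and
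$$
DF^j(x)=(1+o(1))\frac{u(F^j(x))}{u(x)}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J$ be the interval given by tameness. Then $\mu(3J)\leq3$. We use an affine coordinate in which $|J|=1$.

\emph{Bounds on $u$.} Since $\tau>\eta$, there is $y\in J$ with $F(y)\in J$. If $y_0$ is the left endpoint of $3J$, then $y-y_0\geq1$ and $F(y)-F(y_0)\leq F(y)-y_0\leq2$. So $DF\leq2$ somewhere in $3J$. By regularity and~\eqref{derivative},
\begin{equation}\label{ugevrey}
|D^ku|\leq Ck!^s\quad\text{on }3J,\qquad k\geq0.
\end{equation}
Let $x\in J$ with $u(x)\leq1$. For $|z|\leq\sqrt{u(x)}$, the positivity of $u$ gives
$$
u(x+z)\leq u(x+z)+u(x-z)\leq2u(x)+Cz^2\leq Cu(x).
$$
Applying~\eqref{count} to this interval of radius $\sqrt{u(x)}$, we find $c/\sqrt{u(x)}\leq3/\eta+1$. Therefore
\begin{equation}\label{ulower}
c\eta^2\leq u\leq C\quad\text{on }J.
\end{equation}

\emph{Choice of $J'$.} Let $K=\lceil4\Lambda\rceil$ and $\lambda=K^{1-s}/e$. Cut $J$ into at most $CK^{s-1}$ pieces of length at most $\lambda$. On each piece let $P$ be the Taylor polynomial of $u$ of degree $K-1$ at the left endpoint. For $k\leq K$,
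\begin{equation}\label{taylor}
|D^k(u-P)|\leq C\frac{K!^s\lambda^{K-k}}{(K-k)!}\leq Ce^{-K}\Bigl(\frac K\lambda\Bigr)^k\leq C\eta^4\Bigl(\frac K\lambda\Bigr)^k.
\end{equation}
By~\eqref{ulower}, we have $P/2\leq u\leq2P$ and $\eta^3\leq P\leq\eta^{-1}$.

If $P$ is not constant, cut the piece again at the points where $P=\eta^{j\delta}$ for some $j\in\Zz$. There are at most $(4/\delta+1)K$ such points. In this way $J$ is divided into at most $C\Lambda^s$ intervals. Let $J'$ be one of largest measure. It satisfies (1) for some $b\geq c\eta^2$, with $|P|\leq b$ on $J'$.

\emph{Derivatives on $J'$.} Markov's inequality gives $|D^kP|\leq(2K^2/|J'|)^kb$ on $J'$. Put $r=|J'|/(4K^2)$. Using~\eqref{taylor} for $k\leq K$ and~\eqref{ugevrey} for $k>K$, we get for $x\in J'$
$$
[u]_{x,r}\leq Cb\sum_{k\leq K}2^{-k}+C\sum_{k>K}4^{-k}\leq Cb.
$$
By (1) and~\eqref{count}, $|J'|\geq c\Lambda^{-s}\eta^{-\delta}nb$. Hence
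\begin{equation}\label{small}
\frac{nb}r\leq\frac{nb|J'|}{r^2}\leq C\Lambda^{s+4}\eta^\delta=o(1).
\end{equation}
Lemma~\ref{norms}(4) gives $[Du]_{x,r/2}\leq Cb/r=o(1/n)$, which proves (2). It follows that $[1/DF]_{x,r/2}\leq2$, and then
\begin{equation}\label{nonlin}
[D\log DF]_{x,r/4}\leq Cb/r^2,\qquad x\in J'.
\end{equation}

\emph{Iterates.} Let $j\geq0$ and $x,F^j(x)\in J'$, and write $x_i=F^i(x)$. For $i\leq j$, the oscillation of $\log DF^i$ on $[x,F(x)]$ is at most $\int_{J'}|D\log DF|$. This is $o(1)$ by~\eqref{small} and~\eqref{nonlin}. So $DF^i(x)=(1+o(1))u(x_i)/u(x)$. In particular $2nu(x)DF^i(x)\leq3nu(x_i)\leq r/4$, and
$$
\sum_{i<j}\NN\bigl(F,x_i,2nu(x)DF^i(x)\bigr)\leq\frac{Cnb}{r^2}\sum_{i<j}u(x_i)\leq\frac{Cnb|J'|}{r^2}=o(1).
$$
By Lemma~\ref{regular}(2), $F^j$ is $nu(x)$-regular at $x$. The case $j<0$ follows from Lemma~\ref{regular}(3).
\end{proof}

\subsection{Straightening}

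Divide $J'$ into three intervals of equal measure, and let $J''$ be the middle one.

\begin{lemma}\label{chart}
Let $x_0\in J''$, and use the affine coordinate in which $x_0=0$ and $F(0)=1$. Then $u=1+o(1)$ on $[-3n,3n]$. There is an $s$-Gevrey diffeomorphism $\xi$ of $\Rr$ such that
$$
\xi(0)=0,\qquad\xi\circ F=T_1\circ\xi.
$$
At every point of $[-n,n]$ it is $cn$-regular and $D\xi=1+o(1)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{slow}(2), $u=1+o(1)$ on $J'\cap[-3n,3n]$. On each side of $0$, the interval $J'$ contains at least $c\Lambda^{-s}\eta^{-2\delta}n>10n$ fundamental domains. So $[-3n,3n]\subset J'$ by~\eqref{count}.

Fix an $s$-Gevrey function $\chi\geq0$, supported in $[-1,1]$ and with integral one. Set
$$
\rho(x)=\frac1n\sum_{j\in\Zz}\chi\Bigl(\frac{F^j(x)}n\Bigr)DF^j(x),
\qquad
\xi(x)=\int_0^x\rho.
$$
The sum is locally finite, $(\rho\circ F)\,DF=\rho$ and $\int_0^{F(0)}\rho=1$. Therefore $\xi\circ F=\xi+1$.

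Let $|x|\leq n$. At most $3n$ indices $j$ satisfy $|F^j(x)|\leq n$. For these, Lemma~\ref{slow}(3) shows that $DF^j(x)=1+o(1)$ and that $F^j$ is $n/4$-regular at $x$. Consecutive points $F^j(x)/n$ are at distance $(1+o(1))/n$, so comparison with a Riemann sum gives $\rho(x)=1+o(1)$. By invariance $\rho>0$ on $\Rr$, and $\xi$ is a diffeomorphism.

By Lemma~\ref{norms}(1),(3) and~\eqref{derivative}, $[\rho]_{x,cn}\leq C$. After reducing $c$, Lemma~\ref{norms}(2),(4) give $[1/\rho]_{x,cn}\leq2$ and $n[D\rho]_{x,cn}\leq C$. Thus $\NN(\xi,x,cn)\leq C$, and one more reduction of $c$ gives the regularity.
\end{proof}

\section{Renormalization}\label{s:renorm}

\subsection{Renormalization step}

In the coordinate $\xi$ the map $f_\eta$ becomes $T_1$. Hence all the other elements of the action become circle diffeomorphisms.

\begin{proposition}\label{step}
Fix $s>1$, $0<\delta\leq1/100$ and $m\geq1$. The following holds for all small enough $\eta$. Suppose that $\eta$ is $\tau$-tame, and that $\gamma_1,\dots,\gamma_m\in\Gamma$ and $R\geq1$ satisfy
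$$
|\gamma_i|\leq\tau\Bigl(\log\frac1\eta\Bigr)^{-s-\delta},\qquad w(\gamma_i)\leq R,\qquad\ell:=\frac{\tau\eta^{3\delta-1}}R\geq\eta^{-\delta}.
$$
\begin{enumerate}
\item There is an $s$-Gevrey diffeomorphism $\xi$ of $\Rr$, with $\xi\circ f_\eta=T_1\circ\xi$, such that the circle diffeomorphisms $g_i=\xi\circ f_{\gamma_i}\circ\xi^{-1}$ have rotation numbers $\beta_i=\gamma_i/\eta$ and
$$
\|g_i-T_{\beta_i}\|_\ell\leq\exp(-\ell^{1/s}).
$$
\item If $\gamma_1\notin\Qq\eta$, there is an $\ell\eta^{1+\delta}$-tame element $\eta'\in\Zz\eta+\Zz\gamma_1$ with
$$
0<\eta'\leq\exp(-\ell^{1/s}/2).
$$
\end{enumerate}
\end{proposition}

\begin{proof}
We use the notation~\eqref{notation}. Put $n_1=n/R=\ell\eta^{-\delta}$. Then $n\geq n_1\geq\eta^{-2\delta}$, so Lemmas~\ref{slow} and~\ref{chart} apply.

(1) Lemma~\ref{words} gives an interval $J_0\subset J''$, with $\mu(J_0)\geq c\tau\Lambda^{-s}/R$, on which all the $f_{\gamma_i}$ are $|J_0|$-regular. It contains at least $c\Lambda^{-s}\eta^{-2\delta}n_1$ fundamental domains of $F$. By Lemma~\ref{slow}(1),
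$$
|J_0|\geq c\Lambda^{-s}\eta^{-\delta}n_1b\geq n_1b.
$$
So $f_{\gamma_i}$ is $n_1u(x)$-regular at each $x\in J_0$. Apply Lemma~\ref{chart} at the left endpoint of $J_0$, and work in the affine coordinate of that lemma.

Let $j_i=\lfloor\gamma_i/\eta\rfloor$ and $G_i=F^{-j_i}\circ f_{\gamma_i}$, so that $\id\leq G_i<F$. Take $x\in[0,1]$ and $y=f_{\gamma_i}(x)$. For small $\eta$ we have $|\gamma_i|\leq\mu(J')/4$, so $y\in J'$. Also $F^{-j_i}(y)=G_i(x)\in J'$. Hence $F^{-j_i}$ is $\frac13nu(y)$-regular at $y$.

The map $f_{\gamma_i}$ sends $[x,F(x)]\subset J_0$ onto $[y,F(y)]$, and $\log Df_{\gamma_i}$ oscillates by at most $1/2$ on $J_0$. So $Df_{\gamma_i}(x)$ equals $u(y)/u(x)$ up to a factor $e^{1/2}$. By Lemmas~\ref{slow}(3) and~\ref{regular}(1), $G_i$ is $cn_1$-regular at $x$ and $c\leq DG_i(x)\leq C$.

It follows that $g_i=T_{j_i}\circ\xi\circ G_i\circ\xi^{-1}$ is $cn_1$-regular on $[0,1]$, and so everywhere by periodicity. The homeomorphism
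\begin{equation}\label{newh}
\tilde h(t)=\xi(h(\eta t))
\end{equation}
commutes with $T_1$ and satisfies $g_i\circ\tilde h=\tilde h\circ T_{\beta_i}$. So $g_i$ has rotation number $\beta_i$. As $n_1/\ell\to\infty$ and $\ell\to\infty$, Lemma~\ref{periodic} gives the estimate.

(2) Let $B=\exp(\ell^{1/s}/2)$. By Dirichlet's theorem there are integers $j,k$ with $|j|\leq B$ such that $\eta'=j\gamma_1+k\eta$ lies in $(0,\eta/B]$.

By (1) and Lemma~\ref{norms}(4), both $|Dg_1-1|$ and $\NN(g_1,\cdot,\ell/4)$ are at most $CB^{-2}$. So $Dg_1^i=1+o(1)$ for $|i|\leq B$, and Lemma~\ref{regular}(2),(3) show that $g_1^j$ is $c\ell$-regular everywhere. Now
$$
f_{\eta'}=\xi^{-1}\circ T_k\circ g_1^j\circ\xi,\qquad\id<f_{\eta'}<F.
$$
Hence $f_{\eta'}$ is $c\ell$-regular on $[-n/2,n/2]$. The interval $J_1$ with left endpoint $0$ and measure $\ell\eta^{1+\delta}$ has length at most $2(\ell\eta^\delta+1)=o(\ell)$. Thus $3J_1\subset[-n/2,n/2]$, and $f_{\eta'}$ is $|J_1|$-regular there.
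\end{proof}

\subsection{Elements that are tame on long intervals}

The next statement requires no arithmetical condition. It is the only place where the rank is used.

\begin{proposition}\label{tame}
Let $s>1$ and suppose that $\Gamma$ has rank at least three. For every $\epsilon>0$ there are arbitrarily small $\eta\in\Gamma$ which are $(\log1/\eta)^{-\epsilon}$-tame.
\end{proposition}

\begin{proof}
Take $\delta=\min\{1/100,\epsilon/(7s)\}$. We apply Proposition~\ref{step}(2) twice, with $m=1$, and write $\Lambda_i=\log(1/\eta_i)$.

Let $\eta_1$ be a small element given by Lemma~\ref{dirichlet}(1). It is $\tau_1$-tame with $\tau_1=c/p(\eta_1)\geq c\eta_1^{1/2}$. For $R=\eta_1^{-1/3}$, Lemma~\ref{dirichlet}(2) gives $\gamma\in\Gamma_0\setminus\Qq\eta_1$ with $w(\gamma)\leq R$ and
$$
|\gamma|\leq C\tau_1\eta_1^{1/6}\leq\tau_1\Lambda_1^{-s-\delta}.
$$
Here $\ell\geq c\eta_1^{3\delta-1/6}\geq\eta_1^{-1/8}$. We obtain $\eta_2\in\Gamma_0$ with $2\Lambda_2\geq\eta_1^{-1/(8s)}$, which is $\tau_2$-tame for
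$$
\tau_2=\ell\eta_1^{1+\delta}\geq\eta_1\geq(2\Lambda_2)^{-8s}.
$$

Next take $R=\eta_2^{-\delta}$. There is $\gamma\in\Gamma_0\setminus\Qq\eta_2$ with $w(\gamma)\leq R$ and
$$
|\gamma|\leq C\eta_2^\delta\leq\tau_2\Lambda_2^{-s-\delta}.
$$
This time $\ell=\tau_2\eta_2^{4\delta-1}\geq\eta_2^{5\delta-1}$. We obtain $\eta_3$ with $2\Lambda_3\geq\eta_2^{-(1-5\delta)/s}$, which is $\tau_3$-tame for
$$
\tau_3=\ell\eta_2^{1+\delta}\geq\eta_2^{6\delta}\geq(2\Lambda_3)^{-6s\delta/(1-5\delta)}\geq\Lambda_3^{-7s\delta}\geq\Lambda_3^{-\epsilon}.
$$
Finally, $\eta_2$ and $\eta_3$ tend to zero with $\eta_1$.
\end{proof}

\section{Conjugacy to rotations}\label{s:conj}

\subsection{Local conjugacy}

The following theorem is proved in the appendix.

\begin{theorem}\label{local}
Given $s\geq1$, $m\geq1$, $0<\kappa<1$ and $A\geq1$, there is $L_*$ with the following property. Let $L\geq L_*$ and $L^{-A}\leq r\leq L^s$. Let $g_1,\dots,g_m$ be commuting smooth circle diffeomorphisms with rotation vector $\beta$, and let $H$ be a smooth circle diffeomorphism. Suppose that
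\begin{equation}\label{loc1}
\|Dg_i\|_{2r}\leq A,\qquad\|DH-1\|_r\leq\tfrac14,\qquad\|g_i\circ H-H\circ T_{\beta_i}\|_{C^0}\leq e^{-L},
\end{equation}
and that
\begin{equation}\label{loc2}
\log\frac1{\eps_\beta(\nu)}\leq\max\{L,(r\nu)^{1/s}\}^{1-\kappa},\qquad\nu\geq1.
\end{equation}
Then one $s$-Gevrey circle diffeomorphism conjugates every $g_i$ to $T_{\beta_i}$.
\end{theorem}

\subsection{Gevrey conjugation}

\begin{proof}[Proof of Theorem~\ref{main} for $s>1$]
Choose $\theta\in(\vartheta(\alpha),1/s)$. Then choose $\delta\leq1/100$ and $\kappa$, both positive and so small that
$$
\theta(s+2\delta)<1,\qquad\frac\theta{1-5\delta}<\frac{1-\kappa}s.
$$
By Proposition~\ref{tame} there is an arbitrarily small $\eta$ which is $\Lambda^{-\delta}$-tame, where $\Lambda=\log(1/\eta)$. Apply Lemma~\ref{generators} with $t=\Lambda^{-s-2\delta}$. The resulting generators satisfy
$$
w(\gamma_i)\leq\exp\bigl(C\Lambda^{\theta(s+2\delta)}\bigr)\leq\eta^{-\delta}.
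$$
So Proposition~\ref{step}(1) applies with $m=d+2$, $R=\eta^{-\delta}$ and
$$
\ell=\Lambda^{-\delta}\eta^{4\delta-1}\geq\eta^{5\delta-1}.
$$

The renormalized maps $g_i$ satisfy~\eqref{loc1} with $H=\id$, $A=2$, $L=\ell^{1/s}$ and $r=\ell/4$. By Lemma~\ref{generators}, for small $\eta$ and all $\nu\geq1$,
$$
\log\frac1{\eps_\beta(\nu)}\leq C\Bigl(\frac\nu\eta\Bigr)^\theta\leq C(\ell\nu)^{\theta/(1-5\delta)}\leq(r\nu)^{(1-\kappa)/s}.
$$
Hence Theorem~\ref{local} linearizes the $g_i$. The $\beta_i$ generate a dense subgroup of $\Rr$, so this linearization agrees with the map $\tilde h$ of~\eqref{newh} up to a translation. Therefore $h(t)=\xi^{-1}(\tilde h(t/\eta))$ is an $s$-Gevrey diffeomorphism.
\end{proof}

\subsection{Analytic conjugation}

The next proposition holds in every rank.

\begin{proposition}\label{analytic}
Suppose that the $f_i$ are analytic, and that $h$ is an $s'$-Gevrey diffeomorphism for some $s'>1$ with $\vartheta(\alpha)<1/s'$. Then $h$ is analytic.
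\end{proposition}

\begin{proof}
Write $h(x)=x+\sum h_\nu e^{2\pi i\nu x}$, so that $|h_\nu|\leq C\exp(-c|\nu|^{1/s'})$. After conjugating the action by an analytic diffeomorphism $C^\infty$-close to $h$, we may assume that $\sum2\pi|\nu h_\nu|\leq1/8$.

For large $N$ let $H$ be the truncation of $h$ to $|\nu|\leq N$. Put
$$
L=N^{1/s'}/\log N,\qquad r=L/N.
$$
We check the hypotheses of Theorem~\ref{local} with $s=1$. For $|\nu|\leq N$ we have $r|\nu|\leq|\nu|^{1/s'}/\log N$. By dominated convergence, for large $N$,
$$
\|DH-1\|_r\leq\sum_{|\nu|\leq N}2\pi|\nu h_\nu|e^{2\pi r|\nu|}\leq\frac14.
$$
The error in~\eqref{loc1} is at most $C\|H-h\|_{C^0}\leq e^{-L}$. Since $L^{-2s'}\leq r$ and $r\to0$, the conditions on $r$ and on $Df_i$ hold with $A$ independent of $N$.

Finally choose $\theta$ and $\kappa$ with $\vartheta(\alpha)<\theta<(1-\kappa)/s'$. For large $N$ and all $\nu\geq1$,
$$
C\nu^\theta\leq\bigl(L\max\{1,\nu/N\}\bigr)^{1-\kappa},
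$$
which gives~\eqref{loc2}. The resulting analytic conjugacy is $h$, up to a translation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} for $s=1$]
Choose $s'>1$ with $\vartheta(\alpha)<1/s'$. The action is $s'$-Gevrey, so $h$ is an $s'$-Gevrey diffeomorphism by the case already proved. Apply Proposition~\ref{analytic}.
\end{proof}

\subsection{Necessity of the hypotheses}

\begin{remark}\label{rank two}
Let $0<\theta<1$. Define $\alpha\in\Rr$ by the partial quotients $a_{n+1}=\lceil\exp(a_n^\theta)\rceil$, with $a_1$ large. Then $\log q_{n+1}=O(q_n^\theta)$, so $\vartheta(\alpha)\leq\theta$. Yoccoz proved that numbers with $\exp(a_n^\theta)\leq a_{n+1}\leq\exp(a_n)$ for all $n$ are not in $\mathcal H$. He also proved that every irrational number outside $\mathcal H$ is the rotation number of an analytic diffeomorphism which is not analytically linearizable (see~\cite{Y02,EFK}). By Proposition~\ref{analytic}, this diffeomorphism is not $s$-Gevrey linearizable for any $1\leq s<1/\theta$. So Theorem~\ref{main} fails in rank two, for every $s$.
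\end{remark}

\begin{proof}[Proof of Theorem~\ref{sharp}]
Let $\phi^t$ be the flow of $X(x)=(2+\cos2\pi x)/\sqrt3$. Since $\int_0^1dx/X=1$, the map $U(t)=\phi^t(0)$ is an analytic circle diffeomorphism, with $U(0)=0$ and $DU(0)=\sqrt3$. Put $U_q(t)=U(qt)/q$, so that $\|U_q-\id\|_{C^0}\leq1/q$. Let $t_i$ be the difference between $q\alpha_i$ and its nearest integer. Then
$$
U_q\circ T_{\alpha_i}\circ U_q^{-1}(x)=x+\alpha_i+\frac{\psi_i(qx)}q,\qquad\psi_i=\phi^{t_i}-T_{t_i}.
$$

Let $\eps=\eps_\alpha(q)$ be small and $Y=\log(1/\eps)/(4\pi)$. For $|\operatorname{Im}x|\leq Y+1$ we have $|X|\leq C\eps^{-1/2}$. So $\psi_i$ is holomorphic and bounded by $C\eps^{1/2}$ for $|\operatorname{Im}x|\leq Y$, and its $k$-th Fourier coefficient is at most $C\eps^{(1+|k|)/2}$. By~\eqref{exp},
\begin{equation}\label{akestimate}
\|U_q\circ T_{\alpha_i}\circ U_q^{-1}-T_{\alpha_i}\|_r\leq C\sum_{k\in\Zz}\eps^{(1+|k|)/2}\exp\bigl(s(2\pi rq)^{1/s}|k|\bigr).
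\end{equation}
Let $s>s_*:=\max\{1,1/\vartheta(\alpha)\}$. Then $q^{-1/s}\log(1/\eps_\alpha(q))\to\infty$ along some sequence of $q$. Along it, \eqref{akestimate} tends to zero for every $r$.

This convergence survives conjugation by a fixed analytic diffeomorphism. Indeed, as $s>1$, analytic periodic functions have finite norm for every $r$. By Lemma~\ref{norms}, the conjugated maps minus their limit stay bounded in every norm. These differences tend to zero uniformly, hence with each derivative by interpolation. The bound at radius $2r$ controls the tail of the series at radius $r$, so they tend to zero in every norm.

Take $s_n\downarrow s_*$ and $r_n\uparrow\infty$, with $r_0\geq1$. Define $h_0=\id$, $h_{n+1}=h_n\circ U_{Q_n}$ and $f_{i,n}=h_n\circ T_{\alpha_i}\circ h_n^{-1}$. Given $0<\epsilon<1/4$, we can choose the integer $Q_n$ arbitrarily large and such that $\|f_{i,n+1}-f_{i,n}\|_{r_n}\leq2^{-n}\epsilon$ in the norm of index $s_n$.

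We have $h_n(0)=0$ and $Dh_n(0)=3^{n/2}$, so there is $z_n>0$ with $h_n(z_n)\geq3^{n/2}z_n/2$. We also require of $Q_j$, for $j\geq n$, that $\|h_{j+1}-h_j\|_{C^0}\leq2^{-j-1}z_n$.

The limits $f_i=\lim f_{i,n}$ are commuting diffeomorphisms, and they are $s$-Gevrey for all $s>s_*$. They lie within $2\epsilon$ of the rotations in the first norm, which is arbitrary. The uniform limit $h=\lim h_n$ is non-decreasing and satisfies $f_i\circ h=h\circ T_{\alpha_i}$. If $h$ were constant on an interval, it would be constant on all the $\Gamma$-translates of that interval, hence on $\Rr$. So $h$ is a homeomorphism. Since $h(0)=0$ and $h(z_n)/z_n\to\infty$, it is not Lipschitz.
\end{proof}

\appendix

\section{Proof of Theorem~\ref{local}}

Put $L_n=(3/2)^nL$, $\sigma_n=L_n^{-\kappa/4}$, $r_0=r$ and $r_{n+1}=(1-\sigma_n)^2r_n$. If $L_*$ is large, then $r_n\geq r/2$ and $\sum1/L_n\leq1/4$. Starting from $H_0=H$, we construct circle diffeomorphisms $H_n$ such that
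\begin{equation}\label{induction}
\|DH_n-1\|_{r_n}\leq\frac14+\sum_{j<n}\frac1{L_j},\qquad\|g_i\circ H_n-H_n\circ T_{\beta_i}\|_{C^0}\leq e^{-L_n}.
\end{equation}

To describe one step we write $H,L,\sigma$ for $H_n,L_n,\sigma_n$, and $S_i$ for $T_{\beta_i}$. The letter $P$ stands for any quantity bounded by $CL^C$, with $C$ depending only on $s,m,\kappa,A$. Let
$$
E_i=g_i\circ H-H\circ S_i,\qquad W_i=\frac{E_i}{DH\circ S_i}.
$$
We have
\begin{equation}\label{DE}
DE_i=(Dg_i\circ H)\,DH-DH\circ S_i.
\end{equation}
Lemma~\ref{norms} gives $\|E_i\|_{r_n},\|W_i\|_{r_n}\leq P$. Also $\|D^2g_i\|_{C^0}\leq P$.

\subsection*{Truncation}
Let $N=(20L)^s/r$, so that $1\leq N\leq P$. Let $z$ be periodic with $\|z\|_{r_n}\leq P$. For $k=\lceil3L\rceil$ and $|\nu|\geq N$,
$$
|\hat z(\nu)|\leq P\Bigl(\frac{k^s}{2\pi r_n|\nu|}\Bigr)^k\leq Pe^{-3L}\Bigl(\frac N{|\nu|}\Bigr)^k.
$$
Therefore
\begin{equation}\label{tail}
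\sum_{|\nu|\geq N}|\nu\,\hat z(\nu)|\leq Pe^{-3L}.
\end{equation}
Taking $z=E_i$ and bounding the lower modes by $e^{-L}$, we get $\|DE_i\|_{C^0}\leq Pe^{-L}$.

\subsection*{Commutation}
By Taylor's formula and~\eqref{DE},
$$
g_i\circ g_j\circ H=H\circ S_iS_j+(DH\circ S_iS_j)(W_i\circ S_j+W_j)+O(Pe^{-2L}).
$$
The left side is symmetric in $i$ and $j$. So, with $\lambda_i(\nu)=e^{2\pi\sqrt{-1}\,\nu\beta_i}-1$,
\begin{equation}\label{cocycle}
\lambda_j(\nu)\widehat W_i(\nu)=\lambda_i(\nu)\widehat W_j(\nu)+O(Pe^{-2L}).
\end{equation}

\subsection*{The correction}
Let $\Omega=\exp((20L)^{1-\kappa})$. By~\eqref{loc2}, for $0<|\nu|<N$ there is $j=j(|\nu|)$ with $|\lambda_j(\nu)|\geq1/\Omega$. Define a real trigonometric polynomial $v$ by $\hat v(\nu)=\widehat W_j(\nu)/\lambda_j(\nu)$ for these $\nu$, and $\hat v(\nu)=0$ otherwise. By~\eqref{tail} and~\eqref{cocycle}, for every $i$,
\begin{equation}\label{cohom}
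v\circ S_i-v=W_i-\widehat W_i(0)+O(P\Omega e^{-2L}).
\end{equation}
The two bounds on $W_j$ give
$$
\|D^kv\|_{C^0}\leq P\Omega\min\{(2\pi N)^ke^{-L},\ k!^sr_n^{-k}\}.
$$
Use the first bound for $k\leq L^{1-\kappa/2}$ and the second for larger $k$. Since $Nr=(20L)^s$, for large $L_*$ we obtain
$$
\|v\|_{(1-\sigma)r_n}\leq P\Omega\Bigl(e^{-L/2}+\sigma^{-1}\exp(-L^{1-3\kappa/4})\Bigr)\leq\exp(-L^{1-\kappa}).
$$
Set $H_{n+1}=H+v\,DH$. By Lemma~\ref{norms}(1) and (4),
$$
\|DH_{n+1}-DH\|_{r_{n+1}}\leq P\exp(-L^{1-\kappa})\leq1/L.
$$
This proves the first part of~\eqref{induction} at the index $n+1$. In particular $H_{n+1}$ is a diffeomorphism.

\subsection*{The new error}
By~\eqref{DE} and~\eqref{cohom},
\begin{align*}
g_i\circ H_{n+1}-H_{n+1}\circ S_i&=E_i+v\,DE_i-(DH\circ S_i)(v\circ S_i-v)+O(Pv^2)\\
&=\widehat W_i(0)\,DH\circ S_i+O(P\Omega^2e^{-2L}).
\end{align*}
The left side vanishes somewhere, because $H_{n+1}^{-1}\circ g_i\circ H_{n+1}$ has rotation number $\beta_i$. Hence $\widehat W_i(0)=O(P\Omega^2e^{-2L})$, and the new error is at most $P\Omega^2e^{-2L}\leq e^{-3L/2}$. This completes the induction.

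The maps $H_n$ converge with all their derivatives to a map $H_\infty$ with $\|DH_\infty-1\|_{r/2}\leq1/2$. It is an $s$-Gevrey circle diffeomorphism, and $g_i\circ H_\infty=H_\infty\circ T_{\beta_i}$ for all $i$. \qed

\begin{thebibliography}{99}

\bibitem{AK} D.~V. Anosov and A.~B. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. {\em Trans. Moscow Math. Soc.}, 23:1--35, 1970.

\bibitem{B} A.~Bounemoura. Optimal linearization of vector fields on the torus in non-analytic Gevrey classes. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 39:501--528, 2022.

\bibitem{BF} A.~Bounemoura and J.~F\'ejoz. KAM, $\alpha$-Gevrey regularity and the $\alpha$-Bruno-R\"ussmann condition. arXiv:1705.06909.

\bibitem{DKN} B.~Deroin, V.~Kleptsyn, and A.~Navas. Sur la dynamique unidimensionnelle en r\'egularit\'e interm\'ediaire. {\em Acta Math.}, 199:199--262, 2007.

\bibitem{EFK} H.~Eliasson, B.~Fayad, and R.~Krikorian. Jean-Christophe Yoccoz and the theory of circle diffeomorphisms. arXiv:1810.07107.

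\bibitem{FK} B.~Fayad and K.~Khanin. Smooth linearization of commuting circle diffeomorphisms. {\em Ann. of Math.}, 170:961--980, 2009.

\bibitem{H} M.~R. Herman. Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 49:5--233, 1979.

\bibitem{KN} L.~Kuipers and H.~Niederreiter. {\em Uniform distribution of sequences}. Wiley, 1974.

\bibitem{LDG} J.~Lopes Dias and J.~P. Gaiv\~ao. Renormalization of Gevrey vector fields with a Brjuno type arithmetical condition. arXiv:1706.04510.

\bibitem{MS} J.-P. Marco and D.~Sauzin. Stability and instability for Gevrey quasi-convex near-integrable Hamiltonian systems. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 96:199--275, 2002.

\bibitem{M} J.~Moser. On commuting circle mappings and simultaneous Diophantine approximations. {\em Math. Z.}, 205:105--121, 1990.

\bibitem{PM} R.~P\'erez-Marco. Nonlinearizable holomorphic dynamics having an uncountable number of symmetries. {\em Invent. Math.}, 119:67--127, 1995.

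\bibitem{P} B.~Petkovi\'c. Simultaneous renormalization of commuting circle diffeomorphisms. arXiv:2610.05049.

\bibitem{S} A.~J. Schwartz. A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds. {\em Amer. J. Math.}, 85:453--458, 1963.

\bibitem{Y84} J.-C. Yoccoz. Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne. {\em Ann. Sci. \'Ecole Norm. Sup.}, 17:333--359, 1984.

\bibitem{Y95} J.-C. Yoccoz. Petits diviseurs en dimension 1. {\em Ast\'erisque}, 231, 1995.

\bibitem{Y02} J.-C. Yoccoz. Analytic linearization of circle diffeomorphisms. In {\em Dynamical systems and small divisors}, volume 1784 of {\em Lecture Notes in Mathematics}. Springer, 2002.

\end{thebibliography}

\end{document}
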